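\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Homogenisation of fronts for planar curvature flow with sign-changing periodic forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a plane curve moving with normal velocity $g(x)-\kappa$, where $\kappa$ is its curvature and $g$ is periodic. Caffarelli and Monneau proved that for positive $g$ the motion is governed on large scales by a first-order equation. When $g$ changes sign this can fail: a front may be pinned in some directions, shed islands, or split into fingers. The large-scale motion has been known only under hypotheses that exclude some of these effects.

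We treat Lipschitz forcing of arbitrary sign and size. We prove that unless fronts split into fingers, only one of the two phases can ever invade the other, and the interface converges, for all initial data, to the solution of a single Hamilton-Jacobi equation with continuous Hamiltonian. Whatever is left behind consists of islands of microscopic size. This yields a necessary and sufficient condition for homogenisation in the usual uniform sense. Finally, we show that fingers must run along a rational direction, which is the only one along which straight fronts of both orientations are pinned. In particular, the interface converges for every medium with the symmetry of a quarter turn.
\end{abstract}

{\noindent\bf Keywords:} Forced Curvature Flow, Homogenisation, Pinning, Level-Set Method, Effective Hamiltonian.

\section{Introduction}\label{sec:int}

Forced curvature flow is a basic model for a dislocation or phase boundary in a heterogeneous solid \cite{CB}. The boundary of a region $E\subset\R^2$ moves with outward normal velocity
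\begin{equation}\label{law}
V=g(x)-\kappa ,
\end{equation}
where the curvature $\kappa$ is positive for a disc. This is the gradient flow of $\Per(E)-\int_E g$. Throughout, $g$ is Lipschitz and $\Z^2$-periodic, with no other restriction. We write $\T^2=\R^2/\Z^2$, $g^\pm=\max\{\pm g,0\}$ and
$$M=\max|g|,\qquad R=1+\frac12\int_{\T^2}|g| .$$

In level-set form, with $E=\{u>\lambda\}$, the law (\ref{law}) reads
\begin{equation}\label{flow}
u_t=F(x,Du,D^2u),\qquad F(x,q,X)=\tr\Big[\Big(I-\frac{q\otimes q}{|q|^2}\Big)X\Big]+g(x)|q| .
\end{equation}
Let $S_tf$ be the viscosity solution with uniformly continuous initial value $f$. To view the motion from afar, fix a uniformly continuous $u_0$ and put
$$u^\eps(x,t)=\eps\,\big(S_{t/\eps}f^\eps\big)(x/\eps),\qquad f^\eps(y)=\eps^{-1}u_0(\eps y).$$
The level sets of $u^\eps$ move with velocity $g(x/\eps)-\eps\kappa$. We say that $g$ {\em homogenises uniformly} if $u^\eps$ converges locally uniformly as $\eps\to0$, for every $u_0$.

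Lions and Souganidis \cite{LS} proved uniform homogenisation when $g^2>|Dg|$. Caffarelli and Monneau \cite{CM} proved it for all $g>0$ in the plane, and showed that this is false in dimension three. They also allowed $g$ to change sign, provided that some compactly supported subsolution expands in all directions. Dirr, Karali and Yip \cite{DKY} constructed pulsating fronts when $g$ is small together with its derivatives. For general sign-changing $g$ there are counterexamples \cite{DKY,CLS}, and laminated media have been studied in detail \cite{CLS,CN}. The problem addressed here is to determine, for a general planar medium, when a front has an effective law of motion and what can prevent it.

For $p\in\R^2$ let $\ell_p(x)=p\cdot x$. The function $h_p(\cdot,t)=S_t\ell_p-\ell_p$ is periodic, and we define the {\em head} and {\em tail Hamiltonians}
$$H^+(p)=\lim_{t\to\infty}\frac1t\max h_p(\cdot,t),\qquad H^-(p)=\lim_{t\to\infty}\frac1t\min h_p(\cdot,t).$$
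For $g>0$ the corresponding speeds were studied by Gao and Kim \cite{GK}. The {\em approximate corrector} $w^\delta=w_p^\delta$ is the periodic solution of
\begin{equation}\label{cell}
\delta w^\delta=F(x,p+Dw^\delta,D^2w^\delta),\qquad\delta>0 .
\end{equation}
One can think of $\delta w^\delta(x)$ as the speed of the front measured at the point $x$ of the cell. Its extreme values tend to $H^\pm(p)$ (Lemma~\ref{abel}).

\begin{definition}\label{def:finger}
The forcing $g$ {\em fingers} if there are $p\in\R^2$, numbers $a<b$ and a sequence $\delta\to0$ along which each of the sets $\{\delta w_p^\delta<a\}$ and $\{\delta w_p^\delta>b\}$ contains a non-contractible loop of $\T^2$.
\end{definition}

So a medium that fingers has unbounded fast lanes separated by unbounded slow ones.

A front may also pass round an obstacle and leave an island behind. To discard islands, for a continuous function $f$ and $r>0$ we set
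$$\F_rf(x)=\inf\big\{\max_\gamma f\ \big|\ \gamma\text{ is a path through }x\text{ of diameter at least }r\big\}.$$
Then $\{\F_rf<\lambda\}$ is obtained from $\{f<\lambda\}$ by deleting the components of diameter at most $r$. We apply $\F_r$ in the space variable only.

The substitution $(u,g)\mapsto(-u,-g)$ exchanges the two phases and replaces $H^\pm(p)$ by $-H^\mp(-p)$. We call it {\em reversal}. It preserves the property of fingering. We can now state the three main results.

\begin{thmA}
Suppose that $g$ does not finger. Then $H^+$ and $H^-$ are continuous, and either $H^-\ge0$ everywhere or $H^+\le0$ everywhere. After reversal if necessary, assume the former. Then either $H^-\equiv H^+$ or $H^-\equiv0$. For each uniformly continuous $u_0$, let $u^\pm$ be the viscosity solutions of
$$u^\pm_t=H^\pm(Du^\pm),\qquad u^\pm(\cdot,0)=u_0 .$$
As $\eps\to0$, locally uniformly on $\R^2\times[0,\infty)$,
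$$\F_{R\eps}u^\eps\to u^+,\qquad \max_{|y-x|\le R\eps}u^\eps(y,t)\to u^+(x,t),\qquad \min_{|y-x|\le R\eps}u^\eps(y,t)\to u^-(x,t).$$
\end{thmA}

In terms of sets, the following holds for small $\eps$. A compact subset of $\{u^+<\lambda\}$ lies entirely in the phase $\{u^\eps<\lambda\}$. A compact subset of $\{u^+>\lambda\}$ meets that phase, at each time, only in components of diameter at most $R\eps$. The Hamiltonian $H^+$ is allowed to vanish in some directions and not in others, so partially pinned media are included.

We call a non-empty compact set $K$ {\em persistent for $g$} if its indicator function is a time-independent subsolution of (\ref{flow}). An example is the closed region bounded by a $C^2$ Jordan curve on which $\kappa\le g$. A set that is persistent for $-g$ is an island which the phase $\{u>\lambda\}$ cannot enter.

\begin{thmB}
{\rm(i)} Uniform homogenisation fails if and only if at least one of the following holds:
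\begin{itemize}
\item[\rm(a)] $g$ fingers;
\item[\rm(b)] $H^+(p)>0$ for some $p$, and some set is persistent for $-g$;
\item[\rm(c)] $H^-(p)<0$ for some $p$, and some set is persistent for $g$.
\end{itemize}
{\rm(ii)} The hypothesis of Theorem~A is necessary. Namely, if $H^-\ge0$ and $\F_{R\eps}u^\eps\to\ell_p+tH^+(p)$ locally uniformly for each linear initial value $u_0=\ell_p$, then $g$ does not finger.
\end{thmB}

The last result shows that fingering forces a very particular pattern of pinning.

\begin{thmC}
Suppose that $g$ fingers. After reversal if necessary, there are a primitive vector $e\in\Z^2$ and $s>0$ such that $\int_{\T^2}g^+\ge2|e|$ and
$$H^+(q)=H^-(q)=0\ \text{ if }q\cdot e=0,\qquad H^+(q)\ge s\,q\cdot e\ \text{ if }q\cdot e>0 .$$
\end{thmC}

\begin{corollary}\label{cor}
The conclusions of Theorem~A hold in each of the following cases:
\begin{itemize}
\item[\rm(1)] the number of lines through $0$ on which $H^+$ and $H^-$ both vanish is not exactly one;
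\item[\rm(2)] $g$ is invariant under a rotation through $\pi/2$ about some point;
\item[\rm(3)] $\int_{\T^2}g^+<2$ and $\int_{\T^2}g^-<2$;
\item[\rm(4)] $g\ge0$, and $\{g=0\}$ contains no line of rational direction. In this case $g$ homogenises uniformly.
\end{itemize}
\end{corollary}

Both fingers and islands occur; simple examples are in Appendix~A. When $g$ fingers we do not identify the limit of $u^\eps$ for general initial data.

\vskip1ex
{\noindent\bf Remark:} The closest results that allow for islands are those of Fischer and Ingmanns \cite{FI1,FI2} on random media. They disregard small enclosures and approximate the initial set by sets that can only grow, and we use both of these ideas. Their theorems are quantitative, but assume a positive effective minimum speed, which excludes pinned directions. For a related model in the parabolic scaling, Feldman and Morfe \cite{FM} raised the possibility that the bulk of a front obeys an effective law although bubbles are left behind. Theorem~A proves a statement of this kind for (\ref{law}).
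\vskip1ex

The proofs combine the order-preserving property of the flow with its gradient structure. The energy bounds the length of suitable level curves of a regularised corrector, independently of $\delta$. If these curves are contractible, the fast part of the cell percolates. We then use the corrector as a calibration to show that it lies inside every periodic minimiser of the energy. From this we construct a bounded region that contains a whole cell and can never shrink. Its existence makes the motion irreversible on large scales, and in an irreversible motion the islands have no influence on the front.

Section~\ref{sec:pre} collects standard facts. The level curves and the region just mentioned are treated in Section~\ref{sec:nuc}, and the theorems are proved in Section~\ref{sec:pf}. Section~\ref{sec:dis} contains comments and questions. Two appendices give the examples and a routine existence argument.

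\section{Preliminaries}\label{sec:pre}

\subsection{The level-set flow}

Subsolutions and supersolutions are meant in the viscosity sense. Where the spatial gradient of a test function vanishes, it suffices to consider test functions whose Hessian also vanishes, with $F(x,0,0)=0$ \cite{BG,Gi}. We use the following facts, for which see \cite{GGIS,BSS,CIL,Gi}.

\begin{itemize}
\item[(V1)] For uniformly continuous $f$, the solution $S_tf$ is uniformly continuous on $\R^2\times[0,T]$. The semigroup $S_t$ preserves order, and commutes with addition of constants and with integer translations. For bounded $f$, a bounded subsolution that starts below $f$ stays below $S_tf$, and likewise for supersolutions. Comparison also holds on bounded domains of the plane or of a cylinder, given order on the parabolic boundary.
\item[(V2)] Composition with a continuous non-decreasing function preserves sub- and supersolutions. The indicator function of a closed superlevel set of a subsolution is a subsolution. Upper half-relaxed limits $\limsup^*$ of subsolutions are subsolutions, as are upper semicontinuous envelopes of their suprema. The dual statements hold for supersolutions and $\liminf_*$. A test function need only touch for times up to the time of contact.
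\item[(V3)] If $f_j,f$ are uniformly continuous and $f_j\ge f-o(1)$ locally uniformly, then $S_tf_j\ge S_tf-o(1)$ locally uniformly. (For bounded functions this follows from stability and comparison. The general case follows by truncation, using (V2).)
\item[(V4)] Equation (\ref{cell}) satisfies the comparison principle on $\T^2$. It has a unique continuous solution, and $|\delta w^\delta|\le M|p|$.
\end{itemize}

Let $\theta_0(r)=\min\{1,\max\{r,0\}\}$. Suppose that the indicator function of a closed set $\{(x,t)\,|\,x\in K_t\}$ is a subsolution. Comparing it with $\theta_0(S_tf-\mu+1)$ gives
\begin{equation}\label{sets}
f\ge\mu\text{ on }K_0\quad\Longrightarrow\quad S_tf\ge\mu\text{ on }K_t .
\end{equation}

For $\sigma>0$ we can approximate $u_0$ to within $\sigma$ by a function with bounded first and second derivatives. Comparison then gives
\begin{equation}\label{initial}
|u^\eps(x,t)-u_0(x)|\le2\sigma+C_\sigma t\qquad(0<\eps\le1).
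\end{equation}
For continuous $H$, the equation $u_t=H(Du)$ satisfies the comparison principle in the class of functions obeying such bounds.

\subsection{Head and tail speeds}

By (V1), $\max h_p(\cdot,t)$ is subadditive in $t$ and $\min h_p(\cdot,t)$ is superadditive. Also $|h_p|\le M|p|t$. So the limits $H^-\le H^+$ exist, and by (V2) they are positively homogeneous of degree one. Moreover $H^+(p)=\inf_{t>0}t^{-1}\max h_p(\cdot,t)$. By (V3) and its reversal this is an infimum of continuous functions of $p$. Hence $H^+$ is upper semicontinuous.

We always write $U=\ell_p+w^\delta$. By (\ref{cell}), $U+vt$ is a subsolution of (\ref{flow}) where $\delta w^\delta\ge v$, and a supersolution where $\delta w^\delta\le v$. Testing $U$ with a constant shows that
\begin{equation}\label{nomax}
w^\delta\le0\ \text{ at every local maximum of }U .
\end{equation}

\begin{lemma}\label{abel}
We have $\delta\max w^\delta\ge H^+(p)$ and $\delta\min w^\delta\le H^-(p)$, with equality in the limit $\delta\to0$.
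\end{lemma}

\begin{proof}
By reversal it is enough to treat the maximum. The function $U-\min w^\delta+t\,\delta\max w^\delta$ is a supersolution starting above $\ell_p$, which gives the inequality.

Let $v>H^+(p)$, choose $T$ with $\max h_p(\cdot,T)<vT$, and put
$$\chi(x)=\min_{0\le t\le T}\big(h_p(x,t)-vt\big).$$
The minimum is never attained at $t=0$, so $F(x,p+D\chi,D^2\chi)\le v$ in the viscosity sense. Hence $\chi-\min\chi+v/\delta$ is a supersolution of (\ref{cell}). By (V4), $\limsup_{\delta\to0}\delta\max w^\delta\le v$.
\end{proof}

\section{Perforated tori and nuclei}\label{sec:nuc}

In this section $|p|=1$, and from now on $\F=\F_R$. Operators of this kind are known in image analysis as grain filters \cite{CaMo}. Any path in the definition of $\F f(x)$ can be shortened to an admissible one inside $\bar B_R(x)$. So $\F f(x)$ depends only on the values of $f$ in that ball, and
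\begin{equation}\label{filter}
f(x)\le\F f(x)\le\max_{\bar B_R(x)}f .
\end{equation}
The operator $\F$ preserves order and commutes with translations and with addition of constants. Therefore it preserves moduli of continuity. Also $\F\F=\F$, by the description of its sublevel sets.

To integrate by parts we regularise (\ref{cell}), in the manner of Evans and Spruck \cite{ES}. For $0<\eta\le1$ let $\hat w\in C^2(\T^2)$ solve
\begin{equation}\label{reg}
\dv\Big(\frac{D\hat U}{W}+\eta D\hat U\Big)+g=\frac{\delta\hat w}{W},\qquad \hat U=\ell_p+\hat w,\quad W=\sqrt{\eta^2+|D\hat U|^2}.
\end{equation}
Appendix~B shows that $\hat w$ exists, that $|\delta\hat w|\le2M$, and that $\hat w\to w^\delta$ uniformly as $\eta\to0$. We always take $\eta$ so small, depending on $\delta$, that $|\hat w-w^\delta|\le1$. For Lipschitz $\zeta$ on $\T^2$,
\begin{equation}\label{weak}
\int\frac{\delta\hat w}{W}\,\zeta+\int\Big(\frac{D\hat U}{W}+\eta D\hat U\Big)\cdot D\zeta=\int g\zeta .
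\end{equation}
Since $|D\hat U|^2/W\ge W-\eta$, we have
\begin{equation}\label{coerce}
D\hat U\cdot D\hat w/W\ \ge\ W-2\ \ge\ |D\hat w|-3 .
\end{equation}
If $\zeta$ is a non-decreasing function of $\hat w$, then $\int D\hat U\cdot D\zeta=\int D\hat w\cdot D\zeta\ge0$. In particular, the choice $\zeta=\hat w$ gives
\begin{equation}\label{area}
\int W\le 2+2M^2/\delta=:K_\delta .
\end{equation}

\begin{lemma}\label{length}
If $0\le\lambda_1<\lambda_2$, then $\hat w$ has a regular value $\lambda\in(\lambda_1,\lambda_2)$ for which $\{\hat w=\lambda\}\subset\T^2$ has length at most $\int g^++3/(\lambda_2-\lambda_1)$.
\end{lemma}

\begin{proof}
Take $\zeta=\theta_0\big((\hat w-\lambda_1)/(\lambda_2-\lambda_1)\big)$ in (\ref{weak}). The first term is non-negative. So (\ref{coerce}) gives
$$\frac1{\lambda_2-\lambda_1}\int_{\{\lambda_1<\hat w<\lambda_2\}}|D\hat w|\le\int g^++\frac3{\lambda_2-\lambda_1}.$$
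Now apply the coarea formula and Sard's theorem.
\end{proof}

\begin{definition}
A {\em perforated torus} is the complement $\Omega\subset\T^2$ of finitely many (possibly no) disjoint closed topological discs with $C^2$ boundaries, whose lifts to $\R^2$ have diameter less than $R$. We call these lifts the {\em holes}, and write $\tilde\Omega$ for the preimage of $\Omega$ in $\R^2$.
\end{definition}

A regular level set $\{\hat w=\lambda\}$ is a finite union of disjoint simple closed curves. Suppose that they are all contractible and have total length less than $2R$. The discs they bound are nested or disjoint. Removing the maximal ones leaves a perforated torus $\Omega_\lambda$. It is connected, so $\hat w-\lambda$ has constant sign on it, and it contains non-contractible loops.

\begin{proposition}\label{perc}
Suppose that $g$ does not finger and $0<a<H^+(p)$. For all small $\delta$ there is a perforated torus $\Omega$ such that $\delta w^\delta>a$ on $\bar\Omega$.
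\end{proposition}

\begin{proof}
Choose $a<a_1<a_2<a_3<a_4<H^+(p)$. For small $\delta$, Lemma~\ref{length} gives regular values $\lambda\in(a_1/\delta,a_2/\delta)$ and $\lambda'\in(a_3/\delta,a_4/\delta)$ whose level sets have length less than $2R$.

Let $\mu\in\{\lambda,\lambda'\}$, and suppose that all components of $\{\hat w=\mu\}$ are contractible. We claim that $\hat w>\mu$ on $\Omega_\mu$ if $\delta$ is small. Otherwise $w^\delta\le a_4/\delta+1$ on $\bar\Omega_\mu$. Since $\max w^\delta\ge H^+(p)/\delta$, the maximum of $w^\delta$ is attained in a hole $D$. At a point where $U$ attains its maximum over $D$ we have $w^\delta\ge H^+(p)/\delta-R$. For small $\delta$ this point is interior to $D$ and $w^\delta>0$ there, contrary to (\ref{nomax}).

It follows that $\{\hat w\ge\lambda'\}$ always contains a non-contractible loop, either in $\{\hat w=\lambda'\}$ or in $\Omega_{\lambda'}$. If $\{\hat w=\lambda\}$ had a non-contractible component along a sequence $\delta\to0$, then $g$ would finger, because $a_2<a_3$. So for small $\delta$ all its components are contractible. By the claim, $\delta w^\delta\ge a_1-\delta>a$ on $\bar\Omega_\lambda$.
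\end{proof}

The first consequence is that a planar front moves at the head speed everywhere outside the holes.

\begin{proposition}\label{front}
Suppose that $g$ does not finger and $0<v<H^+(p)$. There are a perforated torus $\Omega$ and a constant $C$ such that, for all $t\ge0$,
$$h_p(\cdot,t)\ge vt-C\ \text{ on }\bar\Omega,\qquad \F S_t\ell_p\ge\ell_p+vt-C-R\ \text{ on }\R^2 .$$
\end{proposition}

\begin{proof}
Take $a\in(v,H^+(p))$. Fix $\delta$ and $\Omega$ as in Proposition~\ref{perc}, with $a-2R\delta>v$. In each hole $D$ pick a point $x_D$, and set $\mu_D=p\cdot x_D+a/\delta-R$. Then $U>\mu_D$ on $\partial D$. Let
$$A=\tilde\Omega\ \cup\ \bigcup_D\{x\in D\,|\,U(x)\ge\mu_D\}.$$
This set is closed and contains a neighbourhood of the closure of $\tilde\Omega$. On it we have $\delta w^\delta\ge a-2R\delta>v$.

For $\lambda\in\R$ put $K_t=\{x\in A\,|\,U(x)+vt\ge\lambda\}$. Near any point of $A$ we have $K_t=\{U+c(t)\ge0\}$. Here $c(t)=\min\{vt-\lambda,-\mu_D\}$ if the point is interior to a hole $D$, and $c(t)=vt-\lambda$ otherwise. In both cases $0\le c'\le v$, so $U+c(t)$ is a subsolution near that point. Thus the indicator function of $K_t$ is a subsolution.

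On $K_0$ we have $\ell_p\ge\lambda-\max w^\delta$. By (\ref{sets}), $S_t\ell_p\ge\lambda-\max w^\delta$ on $K_t$. As $\lambda$ is arbitrary, $S_t\ell_p\ge U+vt-\max w^\delta$ on $A$. This is the first inequality, with $C=\max w^\delta-\min w^\delta$.

A path in $\bar B_R(x)$ of diameter at least $R$ cannot lie in one hole, so it meets the closure of $\tilde\Omega$. This gives the second inequality.
\end{proof}

The second consequence uses the energy. A front advancing in a single direction rules out retreat in every direction.

\begin{theorem}\label{nucleus}
Suppose that $g$ does not finger and that $H^+(p)>0$ for some $p$. Then there is a set $N\supset[0,1]^2$ which is persistent for $g$.
\end{theorem}

We call $N$ a {\em nucleus}. Comparison of energies by means of maxima and minima, together with density estimates, is a standard technique for minimisers in periodic media \cite{CL}. Here we compare a minimiser with the corrector.

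\begin{proof}
For $f\in BV(\T^2;[0,1])$ let
$$J(f)=\int|Df|-\int gf,\qquad J_0=\inf J .$$
Take $0<a<H^+(p)$, and fix $\delta$ and $\Omega$ as in Proposition~\ref{perc}, with $a/\delta\ge2R+3$.

\vspace{2mm}
{\em Step 1.} We show that for all $f\in BV(\T^2;[0,1])$,
\begin{equation}\label{gap}
\Big(\int_\Omega(1-f)\Big)^2\le\frac{K_\delta}{\delta}\,\big(J(f)-J_0\big).
\end{equation}
By mollification we may assume that $f$ is smooth. Let $\lambda=a/\delta-1$, so that $\hat w>\lambda$ on $\bar\Omega$. Define $\psi$ on $\T^2$ as follows. On $\Omega$ let $\psi=1$. For each removed disc choose one lift $D$ and a point $x_D\in D$, and on it let
$$\psi=\theta_0\big(\hat U-p\cdot x_D-\lambda+R+1\big).$$
Then $\psi=1$ near $\partial D$, so $\psi$ is Lipschitz. At almost every point $D\psi$ equals either $0$ or $D\hat U$. Hence
$$D\hat U\cdot D\psi/W\ge|D\psi|-\eta,\qquad D\hat U\cdot D\psi\ge0 .$$
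Where $\psi>0$ we have $\hat w>\lambda-2R-1\ge1$.

Take $\zeta=(\psi-f)^+$ in (\ref{weak}). Using (\ref{area}) we obtain
\begin{align*}
\delta\int\frac{\zeta}{W}&\le\int g\zeta-\int_{\{\psi>f\}}\big(|D\psi|-|Df|\big)+\eta\big(1+K_\delta\|Df\|_\infty\big)\\
&=J(f)-J(\max\{f,\psi\})+\eta\big(1+K_\delta\|Df\|_\infty\big).
\end{align*}
Here $J(\max\{f,\psi\})\ge J_0$. Also $\zeta=1-f$ on $\Omega$ and $0\le\zeta\le1$, so the Cauchy-Schwarz inequality gives
$$\Big(\int_\Omega(1-f)\Big)^2\le\int\zeta W\int\frac\zeta W\le K_\delta\int\frac\zeta W .$$
Letting $\eta\to0$, with $\Omega$ fixed, proves (\ref{gap}).

\vspace{2mm}
{\em Step 2.} For a large integer $L$ let $Q=[0,L]^2$ and $g_L=g-\dist(\cdot,Q)\le g$. Consider
$$\mathcal E(E)=\Per(E)-\int_Eg_L$$
on sets of finite area. Intersection with the compact convex set $\{\dist(\cdot,Q)\le M\}$ does not increase $\mathcal E$. So there is a minimiser $E_L$ inside that set, and hence inside a lattice square $Q'\supset Q$ of side $L'=L+2\lceil M\rceil$.

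We use two standard facts about such minimisers in the plane \cite[Chapters 21 and 28]{Ma}. First, $E_L$ can be taken open, and bounded by finitely many disjoint $C^1$ curves. These satisfy $\kappa=g_L$ and are therefore $C^2$. Second, there are $r_0,c_0>0$, depending only on $M$, such that
\begin{equation}\label{density}
|B_r(x)\setminus E_L|\ge c_0r^2\quad\text{if }x\notin E_L,\ B_r(x)\subset Q,\ r\le r_0 .
\end{equation}

Given $f\in BV(\T^2;[0,1])$, use the superlevel sets of $f\mathbf 1_Q$ as competitors. The coarea formula gives $\mathcal E(E_L)\le L^2J(f)+4L$, so $\mathcal E(E_L)\le L^2J_0+4L$. The periodic function
$$f_L=(L')^{-2}\sum_{k\in\Z^2}\mathbf 1_{E_L}(\cdot+k)$$
takes values in $[0,1]$, and $J(f_L)\le(L')^{-2}\mathcal E(E_L)$. Therefore $J(f_L)\to J_0$, and by (\ref{gap})
\begin{equation}\label{fills}
|(\tilde\Omega\cap Q')\setminus E_L|=(L')^2\int_\Omega(1-f_L)=o(L^2).
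\end{equation}

\vspace{2mm}
{\em Step 3.} Push the circle $|x|=R+2$ off the holes, moving each point by less than $R$. This gives a loop $\gamma\subset\tilde\Omega$ with winding number one about every point of $[0,1]^2$. Fix $r\le r_0$ such that the $r$-neighbourhood $\Gamma$ of $\gamma$ lies in $\tilde\Omega$.

There are $L^2-O(L)$ integer translates $\Gamma+k$ inside $Q$, and they overlap with bounded multiplicity. By (\ref{fills}), for large $L$ one of them satisfies $|(\Gamma+k)\setminus E_L|<c_0r^2$. Then $\gamma+k\subset E_L$ by (\ref{density}).

Consider the outer boundary curve of the component of $E_L$ containing $\gamma+k$. It encloses $[0,1]^2+k$, and on it $\kappa=g_L\le g$. The closed region that it bounds, translated by $-k$, is the required set $N$.
\end{proof}

\section{Proofs of main results}\label{sec:pf}

\subsection{Preparation}

We first show that islands do not affect a motion which is monotone in time. Write $T_s=\F\circ S_s$.

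\begin{lemma}\label{filling}
Let $u$ be a uniformly continuous supersolution of (\ref{flow}) on $\R^2\times[0,T]$ which is non-decreasing in $t$. Let $m(t)=\F u(\cdot,t)$. Then $m(t+s)\ge T_sm(t)$ for $0\le t<t+s\le T$.
\end{lemma}

\begin{proof}
We may take $t=0$, and write $f=u(\cdot,0)$. Since $\F\F=\F$, it suffices to prove $m(s)\ge S_s\F f$.

Fix $x_0$, put $\lambda=m(s)(x_0)$, and let $\lambda<\lambda_1<\lambda_2$. By monotonicity $\F f(x_0)\le\lambda$. So the component $O$ of $\{f<\lambda_2\}$ containing $x_0$ contains a path of diameter at least $R$. Since $O$ is path-connected, $\F f<\lambda_2$ on all of $O$.

Define
$$\chi=\theta_0\Big(\frac{u-\lambda}{\lambda_1-\lambda}\Big)\ \text{ for }x\in O,\qquad \chi=1\ \text{ for }x\notin O .$$
Near $\partial O$ we have $u\ge f>\lambda_1$ at all times, so $\chi=1$ there. Hence $\chi$ is a supersolution on the whole plane. It starts above $\theta_0(\F f-\lambda_2)$, which vanishes on $O$. Since $u(x_0,s)\le\lambda$, comparison gives
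$$\theta_0\big(S_s\F f(x_0)-\lambda_2\big)\le\chi(x_0,s)=0 .$$
Thus $S_s\F f(x_0)\le\lambda_2$. Let $\lambda_2\searrow\lambda$.
\end{proof}

\begin{lemma}\label{irrev}
Suppose that there is a nucleus $N$, of diameter $\rho$. Let $f$ be uniformly continuous, with $|f(x)-f(y)|\le\omega$ whenever $|x-y|\le\rho$. Then $S_tf\ge f-\omega$ for all $t\ge0$. For each $T>0$, the function
$$\tilde u(x,t)=\min_{t\le\tau\le T}S_\tau f(x)$$
satisfies the hypotheses of Lemma~\ref{filling}, and $S_tf-\omega\le\tilde u(\cdot,t)\le S_tf$.
\end{lemma}

\begin{proof}
Every point lies in an integer translate of $N$, so (\ref{sets}) gives $S_tf\ge f-\omega$. Applying the semigroup, $S_\tau f\ge S_tf-\omega$ for $\tau\ge t$. This gives the bounds on $\tilde u$.

The function $\tilde u$ is uniformly continuous and non-decreasing in $t$. Suppose that the minimum defining $\tilde u(x_0,t_0)$ is attained at $\tau_0$. For $t\le t_0$ the solution $S_{t+\tau_0-t_0}f$ lies above $\tilde u$, and it touches $\tilde u$ at $(x_0,t_0)$. So a test function touching $\tilde u$ from below at that point also touches this solution from below, for $t\le t_0$. By (V2), $\tilde u$ is a supersolution.
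\end{proof}

The next lemma is a version of the convergence argument for monotone schemes of Barles and Souganidis \cite{BS}. See \cite{Ja} for a related passage from planar to general data.

\begin{lemma}\label{scheme}
Let $P_s$ denote either the family $S_s$ or the family $T_s$. Let $H:\R^2\to\R$ have the following property:
\begin{equation}\label{consistent}
\text{for each }p\text{ and }v<H(p)\text{ there is }s>0\text{ with }P_s\ell_p\ge\ell_p+vs .
\end{equation}
Let $m^\eps$ be uniformly continuous on $\R^2\times[0,T/\eps]$, with $m^\eps(\cdot,\tau+s)\ge P_sm^\eps(\cdot,\tau)$. Suppose that the functions $z^\eps(x,t)=\eps\,m^\eps(x/\eps,t/\eps)$ are locally bounded, uniformly in $\eps$. Then $z=\liminf_*z^\eps$ is a supersolution of $z_t=H(Dz)$ for $0<t<T$.
\end{lemma}

\begin{proof}
Let $z-\phi$ have a strict local minimum at $(x_0,t_0)$, with $\phi$ smooth. Put $p=D\phi(x_0,t_0)$ and $c=\phi_t(x_0,t_0)$. Take $v<H(p)$ and the corresponding $s$.

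Along a sequence $\eps\to0$, the minimum of $z^\eps-\phi$ over a fixed neighbourhood is attained at points $(x_\eps,t_\eps)\to(x_0,t_0)$. Write $x_\eps/\eps=k_\eps+\xi_\eps$ with $k_\eps\in\Z^2$ and $\xi_\eps\in[0,1]^2$. We may assume that $\xi_\eps\to\xi$. The functions
$$f_\eps(y)=m^\eps(y+k_\eps,\,t_\eps/\eps-s)-m^\eps(x_\eps/\eps,\,t_\eps/\eps)$$
satisfy $f_\eps(y)\ge p\cdot(y-\xi)-cs-o(1)$ locally uniformly. By hypothesis $P_sf_\eps(\xi_\eps)\le0$. Using (V3) and the locality of $\F$, we get
$$0\ge P_s\ell_p(\xi)-p\cdot\xi-cs\ge(v-c)s .$$
Hence $c\ge v$, and so $c\ge H(p)$.
\end{proof}

Condition (\ref{consistent}) holds for $P_s=S_s$ and $H=H^-$, by definition of $H^-$. Together with reversal, this shows that for every $g$,
\begin{equation}\label{relaxed}
\begin{array}{l}
\liminf_*u^\eps\text{ is a supersolution of }u_t=H^-(Du),\\[2pt]
\limsup^*u^\eps\text{ is a subsolution of }u_t=H^+(Du).
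\end{array}
\end{equation}

\subsection{Proof of Theorem A}

Suppose first that $H^+\le0\le H^-$ everywhere. Then both vanish, and $u^\eps\to u_0$ locally uniformly by (\ref{relaxed}) and (\ref{initial}). All the conclusions follow. Otherwise, after reversal if necessary, $H^+(p)>0$ for some $p$. We assume this from now on. Theorem~\ref{nucleus} provides a nucleus, of diameter $\rho$ say.

\vspace{2mm}
\noindent{\bf (a) Sign and continuity.} By Lemma~\ref{irrev}, $S_t\ell_p\ge\ell_p-\rho|p|$ for all $p$ and $t$. Hence $H^-\ge0$.

Next, (\ref{consistent}) holds for $P_s=T_s$ and $H=H^+$. Where $H^+(p)>0$ this follows from Proposition~\ref{front} and homogeneity. Where $H^+(p)=0$ it follows from the inequality just obtained.

Fix $p$ and $v<H^+(p)$. Apply (\ref{consistent}) with a slightly larger speed. The function $T_s\ell_q-\ell_q$ is periodic, so by (V3) we have $T_s\ell_q\ge\ell_q+vs$ for all $q$ near $p$. Use Lemma~\ref{irrev} with $f=\ell_q$ and $T=ns$, and then Lemma~\ref{filling} $n$ times. This gives
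$$\F S_{ns}\ell_q\ge\ell_q-\rho|q|+nvs .$$
By (\ref{filter}), $\max h_q(\cdot,ns)\ge nvs-(\rho+R)|q|$. So $H^+(q)\ge v$. Thus $H^+$ is lower semicontinuous, and hence continuous.

\vspace{2mm}
\noindent{\bf (b) Convergence of the front.} Fix $T>0$. Apply Lemma~\ref{irrev} to $f^\eps$ on the time interval $[0,T/\eps]$. Uniform continuity of $u_0$ allows $\omega=o(1/\eps)$. Let $m^\eps=\F\tilde u$, and define $z^\eps$ as in Lemma~\ref{scheme}. By (\ref{filter}),
\begin{equation}\label{squeeze}
u^\eps-o(1)\le z^\eps\le\F_{R\eps}u^\eps\le\max_{|y-x|\le R\eps}u^\eps(y,t).
\end{equation}
By Lemmas~\ref{filling} and \ref{scheme}, $\liminf_*z^\eps$ is a supersolution of $u_t=H^+(Du)$. By (\ref{relaxed}), $\limsup^*u^\eps$ is a subsolution of the same equation. Both obey (\ref{initial}), so comparison gives
$$\limsup\nolimits^*u^\eps\le u^+\le\liminf\nolimits_*z^\eps .$$
Hence the last two functions in (\ref{squeeze}) converge to $u^+$, locally uniformly for $0\le t<T$.

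\vspace{2mm}
\noindent{\bf (c) The lagging phase.} There are two cases.

Suppose that some set $K$ is persistent for $-g$. The reversal of (\ref{sets}) gives $S_tf\le\max_{K+k}f$ on $K+k$, for each $k\in\Z^2$. So $H^-\le0$, and therefore $H^-\equiv0$ and $u^-=u_0$. Every ball of radius $R$ meets a translate $K+k$. Hence $\min_{|y-x|\le R\eps}u^\eps(y,t)\le u_0(x)+o(1)$. Lemma~\ref{irrev} gives $u^\eps\ge u_0-o(1)$, so this minimum converges to $u^-$.

Now suppose that no set is persistent for $-g$. We show that $H^-\equiv H^+$. If not, there are a unit vector $p$ and speeds with
$$0\le H^-(p)<v'<v<H^+(p).$$
Take $\Omega$ and $C$ from Proposition~\ref{front}. For large $t$ we have $\min h_p(\cdot,t)<v't$, and the minimum is attained inside a hole. There are finitely many holes modulo $\Z^2$. So we can find one hole $D$ and times $t_j>j$, growing as fast as we like, with $\min_Dh_p(\cdot,t_j)<v't_j$.

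Put $\mu_j=v't_j+\max_D\ell_p$. If $t_j$ grows fast enough, then $S_t\ell_p>\mu_j$ on $\partial D$ for $t_j-j\le t\le t_j$. Define
$$Z_j=\big\{(x,\tau)\in D\times[-j/2,j/2]\ \big|\ S_{t_j-j/2+\tau}\,\ell_p(x)\le\mu_j\big\}.$$
This compact set does not meet $\partial D\times\R$. So for $|\tau|<j/2$ its indicator function is a subsolution, on the whole plane, of the equation with forcing $-g$. The slice of $Z_j$ at $\tau=j/2$ is non-empty. By comparison with a constant, so is its slice at $\tau=0$.

Hence $\chi=\limsup^*\mathbf 1_{Z_j}$ is a non-zero subsolution on $\R^2\times\R$, supported in $D\times\R$. The upper semicontinuous envelope of the supremum of all its time translates is again a subsolution. It is the indicator function of a non-empty compact subset of $D$, which is thus persistent for $-g$. This is a contradiction.

So $H^-\equiv H^+$. By (\ref{relaxed}), (\ref{initial}) and comparison, $u^\eps\to u^+=u^-$ locally uniformly. In both cases $H^-$ is continuous. \qed

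\subsection{Proof of Theorem B}

(i) Each of (a), (b), (c) implies that $H^-(p)<H^+(p)$ for some $p$. In case (a), Lemma~\ref{abel} gives $H^-(p)\le a<b\le H^+(p)$. In case (b), the reversal of (\ref{sets}) gives $H^-\le0$. Case (c) is the reversal of (b). For $u_0=\ell_p$, the oscillation of $u^\eps(\cdot,1)$ over $[0,\eps]^2$ then tends to $H^+(p)-H^-(p)>0$. So $u^\eps$ does not converge locally uniformly.

Conversely, suppose that none of (a), (b), (c) holds. Then either $H^+\equiv H^-\equiv0$, or, up to reversal, we are in the second case of part (c) of the last proof. In both situations we showed that $u^\eps$ converges locally uniformly.

\vskip1ex
\noindent(ii) Suppose that $g$ fingers, with data $p,a,b$. Since $w^\delta_0=0$ and $w^\delta_p$ is positively homogeneous in $p$, we may take $|p|=1$. By Lemma~\ref{abel}, $0\le a<b\le H^+(p)$. Choose $a<a_1<a_2<v<b$. The assumed convergence gives $s>0$ with $T_s\ell_p\ge\ell_p+vs$. Fix an integer $n$ with $ns(v-a_2)>1$.

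For small $\delta$ in the given sequence, consider
$$u=\min\{\,U+a_2t,\ \ell_p+a_1/\delta+Mt\,\},\qquad0\le t\le ns .$$
The second function is a supersolution. Wherever the first attains the minimum, $\delta w^\delta\le a_1+\delta Mns<a_2$, so it is a supersolution there too. Thus Lemma~\ref{filling} applies to $u$. Let $\mu$ be the minimum of the periodic function $\F u(\cdot,0)-\ell_p$, attained at $x_0$. Then
\begin{equation}\label{toofast}
\F u(\cdot,ns)\ge\ell_p+\mu+nvs .
\end{equation}

A non-contractible loop in $\{\delta w^\delta<a\}$ lifts to an unbounded path, so $\mu\le a/\delta+R$. Choose a path $\gamma\subset\bar B_R(x_0)$ through $x_0$, of diameter at least $R$, on which $u(\cdot,0)\le\ell_p(x_0)+\mu+1$. For small $\delta$ this bound is less than $\ell_p+a_1/\delta$ on $\gamma$. So $u(\cdot,0)=U$ on $\gamma$, and therefore
$$\F u(\cdot,ns)(x_0)\le\ell_p(x_0)+\mu+1+a_2ns .$$
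This contradicts (\ref{toofast}). \qed

\subsection{Proof of Theorem C and its Corollary}

Let $p,a,b$ be as in Definition~\ref{def:finger}, with $|p|=1$, and let $\delta$ run through the given sequence. The interval $(a,b)$ can be replaced by any subinterval. So, after reversal if necessary, we may assume $0<a<b$.

\vspace{2mm}
\noindent{\bf (a) The direction of the fingers.} Choose $a<a_1<a_2<\alpha<\beta<a_3<a_4<b$. Lemma~\ref{length} gives regular values of $\hat w$ in $(a_1/\delta,a_2/\delta)$ and in $(a_3/\delta,a_4/\delta)$, with level sets of length at most $\int g^++o(1)$.

Each of these level sets has a non-contractible component. Otherwise one of the two loops of Definition~\ref{def:finger} would avoid the corresponding perforated torus, and so would lie in a disc. We obtain disjoint non-contractible simple closed curves $\Gamma_1,\Gamma_2$ with
$$\delta w^\delta<\alpha\ \text{ on }\Gamma_1,\qquad \delta w^\delta>\beta\ \text{ on }\Gamma_2 .$$

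Disjoint curves of this kind have the same primitive homology class $\pm e$. A regular level set bounds a region, so it has an even number of non-contractible components. Each has length at least $|e|$. Thus $2|e|\le\int g^++o(1)$. Passing to a subsequence, $e$ is constant and $2|e|\le\int g^+$. Each lift of $\Gamma_1$ or $\Gamma_2$ lies in a strip parallel to $e$ of width $2R$. Below, $C$ denotes constants independent of $\delta$.

\vspace{2mm}
\noindent{\bf (b) Pinning.} Let $n$ be either of the unit vectors perpendicular to $e$. Choose a lift of $\Gamma_1$ in $\{-C<x\cdot n<0\}$ and a lift of $\Gamma_2$ in $\{0<x\cdot n<C\}$. Let $c=(\beta-\alpha)/4$. Let $\theta$ be continuous and non-decreasing, equal to $0$ on $(-\infty,\alpha+c]$ and to $1$ on $[\beta-c,\infty)$.

On the region $|x|+M|t|<c/\delta$ define $\chi^\delta_\pm=\theta(\delta U\pm\delta Mt)$ between the two lifts. Extend it by $0$ beyond the first lift and by $1$ beyond the second. These functions are locally constant near both lifts. Since $|\delta w^\delta|\le M$, it follows that $\chi_-^\delta$ is a subsolution and $\chi^\delta_+$ is a supersolution.

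Their half-relaxed limits are a subsolution and a supersolution on $\R^2\times\R$, with values in $[0,1]$. Both equal $0$ for $x\cdot n<-C$ and $1$ for $x\cdot n>C$. Compare them with $\theta_0(S_t\ell_n+C+1)$ and $\theta_0(S_t\ell_n-C)$ respectively. For all $t\ge0$ we get
$$S_t\ell_n\ge-C\ \text{ on }\{x\cdot n>C\},\qquad S_t\ell_n\le C\ \text{ on }\{x\cdot n<-C\}.$$
By periodicity $h_n$ is bounded. So $H^+(n)=H^-(n)=0$.

\vspace{2mm}
\noindent{\bf (c) Propagation.} Let $x^*\in[0,1]^2$ be a maximum point of $w^\delta$, with value $w^*>b/\delta$. Let $\Sigma\subset\{|x\cdot n|<C\}$ be the open region between two lifts of $\Gamma_1$, one on each side of $x^*$.

Suppose that $p\cdot e=0$. Then $U$ is $e$-periodic, and attains its maximum over $\bar\Sigma$ at a point where $w^\delta\ge w^*-2C$. For small $\delta$ this point lies in $\Sigma$, contrary to (\ref{nomax}). So we can choose the sign of $e$ to make $p\cdot e>0$.

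Let $q\cdot e=p\cdot e$. Then $|\ell_q-\ell_p|\le C_q$ on $\Sigma$, with $C_q$ independent of $\delta$. The function
$$\underline u=U-w^*-C_q+\alpha t$$
is a subsolution on $O=\Sigma\cap\{\delta w^\delta>\alpha\}$, and starts below $\ell_q$ there. On $\partial O$ we have $\delta w^\delta=\alpha$. Hence, on $\partial O$,
$$\underline u\le\ell_q-\frac{b-\alpha}{\delta}+\alpha t\le\ell_q-M|q|t\le S_t\ell_q\qquad\text{for }\ t\le t_\delta:=\frac{b-\alpha}{\delta(\alpha+M|q|)} .$$
Both $\underline u-\ell_q$ and $S_t\ell_q-\ell_q$ are $e$-periodic, so we can apply comparison on the bounded domain $O/\Z e$. Evaluating at $x^*$ gives $h_q(x^*,t_\delta)\ge\alpha t_\delta-2C_q$. Since $t_\delta\to\infty$, we conclude that $H^+(q)\ge\alpha$. By homogeneity, Theorem~C holds with $s=\alpha/(p\cdot e)$. \qed

\vspace{2mm}
\noindent{\bf (d) Proof of Corollary~\ref{cor}.} If $g$ fingers, then by Theorem~C the line perpendicular to $e$ is the only line through $0$ on which $H^+$ and $H^-$ both vanish. This settles (1). In case (2), $H^\pm$ are invariant under a quarter turn, so there cannot be exactly one such line. Case (3) follows from $|e|\ge1$.

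In case (4) let $e\in\Z^2$ be primitive, let $\tau=e/|e|$, and let $n$ be a unit normal to it. Choose a smooth periodic $\tilde g\le g$ so close to $g$ that its average $\bar g$ along each closed line of direction $e$ is positive. Solve $\partial^2_\tau\phi=\bar g-\tilde g$ with $\phi$ smooth and periodic. For small $\sigma>0$ we have $g|n+\sigma D\phi|\ge\sigma g\ge\sigma\tilde g$. So
$$F(x,n+\sigma D\phi,\sigma D^2\phi)\ge\sigma\min\bar g-C\sigma^2>0 .$$
Thus $H^-(n)>0$ for every rational direction $n$, and $g$ does not finger.

Condition (c) of Theorem~B fails because $g\ge0$ implies $H^-\ge0$. Finally, suppose that $K$ is persistent for $-g$. Take $y\notin K$, and test with $-|x-y|^2$ at a point $x\in K$ farthest from $y$. This gives $-2-2g(x)|x-y|\ge0$, which is impossible. So (b) fails too, and $g$ homogenises uniformly. \qed

\section{Discussion}\label{sec:dis}

A dislocation driven through an array of precipitates can bow out between them and leave a loop round each. Theorem~A says that for a periodic array without fingers, in particular for any array with square symmetry, the main line has an effective velocity depending only on its orientation. This holds at every value of the driving force, including the range in which some orientations are still pinned.

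A few points about the statements deserve mention.
\begin{enumerate}
\item The invading phase is not determined by the sign of $\int g$ (see Appendix~A). By (\ref{gap}), if $g$ does not finger and $H^+(p)>0$ for some $p$, then every minimiser of $J$ equals $1$ on a perforated torus. So only the phase that percolates in the periodic ground state can invade.
\item The choice of the lattice $\Z^2$ affects only the constants. For a hexagonal lattice the argument for Corollary~\ref{cor}(2) applies to rotations through $2\pi/3$.
\item The restriction to the plane is essential. It converts a bound on the perimeter of a level set into a bound on the diameter of its contractible components.
\end{enumerate}

The following questions remain.
\begin{enumerate}
\item If $g$ fingers, do the local maxima and minima of $u^\eps$ still converge to solutions of $u_t=H^\pm(Du)$? The inequalities (\ref{relaxed}) hold, but we have not proved the reverse ones.
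\item Does Theorem~A hold in higher dimensions under a suitable symmetry assumption?
\end{enumerate}

\section*{Appendix A: Examples of islands and fingers}

Suppose that $g\ge16$ on a closed horizontal strip of width $1/4$. A disc of radius $1/8$ moving along the strip with speed $8$ is a subsolution. By (\ref{sets}), $H^+(\pm e_1)\ge8$, where $e_1=(1,0)$.

For an example with islands, let $g$ depend only on the distance $d$ to $\Z^2$, with $g\le-8$ for $d\le1/8$ and $g=16$ for $d\ge1/4$. Corollary~\ref{cor}(2) applies. The strip $|x_2-1/2|\le1/8$ shows that $H^+(e_1)\ge8$, and the disc $\bar B_{1/8}(0)$ is persistent for $-g$. So uniform homogenisation fails and $H^-\equiv0$, but the front converges as in Theorem~A. By lowering $g$ where $d\le1/8$ we can make $\int g$ as negative as we like.

For an example with fingers, let $g$ depend only on $x_2$, with $g=16$ for $|x_2|\le1/8$ and $g=-16$ for $|x_2-1/2|\le1/8$. Then $H^+(e_1)\ge8$ and, by reversal, $H^-(e_1)\le-8$. This is incompatible with the conclusion of Theorem~A, so $g$ fingers. Counterexamples of these types go back to \cite{DKY,CLS}.

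\section*{Appendix B: The regularised corrector}

Equation (\ref{reg}) has the form
$$a^{ij}(D\hat w)D_{ij}\hat w-\frac{\delta}{W(D\hat w)}\,\hat w=-g ,$$
where $a^{ij}$ is smooth, with eigenvalues in $[\eta,\eta+1/\eta]$. Freezing the gradient in the coefficients gives a uniquely solvable linear equation on $\T^2$, and so defines a compact map of $C^{1,\gamma}(\T^2)$.

To apply the Leray-Schauder theorem we need a bound for solutions with $g$ replaced by $\sigma g$, $0\le\sigma\le1$. At an extremum of $\hat w$ we have $W=\sqrt{\eta^2+1}\le2$, so $|\delta\hat w|\le2M$. Thus $a^{ij}D_{ij}\hat w$ is bounded in terms of $M$ and $\eta$. The $C^{1,\gamma}$ estimate for uniformly elliptic equations in two variables \cite[Theorem 12.4]{GT} gives the required bound. So a solution exists, and it is $C^2$ by Schauder theory.

Multiplying (\ref{reg}) by $W$ gives $\delta\hat w=F^\eta(x,D\hat U,D^2\hat U)$, where
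$$F^\eta(x,q,X)=\tr\Big[\Big(I-\frac{q\otimes q}{\eta^2+|q|^2}\Big)X\Big]+\sqrt{\eta^2+|q|^2}\,\big(\eta\tr X+g(x)\big).$$
As $\eta\to0$, $F^\eta\to F$ locally uniformly on $\{q\ne0\}$. Also $F^\eta\to0$ as $(q,X,\eta)\to0$. Hence the half-relaxed limits of $\hat w$ are a subsolution and a supersolution of (\ref{cell}). By (V4), $\hat w\to w^\delta$ uniformly.

\end{document}
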